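\documentclass[11pt,leqno,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\CC}{{\cal C}}
\newcommand{\FF}{{\cal F}}
\newcommand{\oF}{{\mathbb F}}
\newcommand{\oC}{{\mathbb C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\eps}{\varepsilon}
\begin{document}

\begin{center}
{\large\bf THE SEMIDEFINITE BOUND BASED ON QUADRUPLES CAN BE\\
EXPONENTIALLY STRONGER THAN THE DELSARTE BOUND}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent
{\small
{\bf Abstract.}
Let $D_q(n,d)$ be Delsarte's linear programming bound for $q$-ary codes of length $n$ and minimum distance $d$, and let $B_q(n,d)$ be the semidefinite bound based on quadruples of words. We prove that for $q=2,3,4$ the ratio $B_q(n,d)/D_q(n,d)$ is exponentially small in $n$ when $d/n$ lies in an open interval around $\frac12-\frac1\pi$, $\frac49-\frac1{\pi\sqrt3}$, and $1-\log2$, respectively. These are the relative distances at which the Delsarte bound has rate $\frac12$. We show that the weight polynomial of a nearly optimal Delsarte solution must be large along a whole curve in the complex plane, and that the constraints on quadruples forbid this near the ends of the curve. The method also shows that a fixed level of the Loyfer--Linial hierarchy for binary linear codes has a smaller exponent than the Delsarte bound near $\frac12-\frac1\pi$.

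}

\medskip
\noindent
{\bf Key words:} code, asymptotic upper bounds, semidefinite programming, Lasserre hierarchy, Delsarte\\
{\bf MSC 2020:} 94B65, 90C22, 05E30, 30E15

\section{Introduction}

Throughout, $q\in\{2,3,4\}$, the alphabet is the field $\oF_q$, and logarithms are natural. The {\em weight} $|v|$ of a word $v\in\oF_q^n$ is its number of nonzero entries, so $|u-v|$ is the Hamming distance. We write $A_q(n,d)$ for the largest size of a code in $\oF_q^n$ whose words have mutual distance at least $d$, and $D_q(n,d)$ for the optimum of Delsarte's linear program [6].

Litjens, Polak, and Schrijver [11] strengthened this program as follows. Let $\CC_k$ consist of the codes with at most $k$ words. Call $x:\CC_4\to[0,\infty)$ {\em feasible} if
\begin{equation}\label{feas}
\begin{array}{l}
\text{(i) $x(\emptyset)=1$,}\\
\text{(ii) $x$ vanishes on codes containing two words at distance less than $d$,}\\
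\text{(iii) the matrix $M(x):=(x(C\cup C'))_{C,C'\in\CC_2}$ is positive semidefinite.}
\end{array}
\end{equation}
Then $B_q(n,d)$ is the largest value of $\sum_vx(\{v\})$ for feasible $x$. This is the second level of the Lasserre hierarchy, with nonnegativity added (cf.\ Laurent [10]). One has $A_q(n,d)\le B_q(n,d)\le D_q(n,d)$, and computations show that the second inequality is often strict. We prove that the difference can be seen in the exponent. Define $\delta_q$ and $\theta_q$ by the following table.

\begin{center}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|c||l|c|}
\hline
$q$&$\delta_q$&$\theta_q$\\
\hline\hline
2&$\frac12-\frac1\pi=0.1816\ldots$&$\pi/2$\\
\hline
3&$\frac49-\frac1{\pi\sqrt3}=0.2606\ldots$&$2\pi/3$\\
\hline
4&$1-\log2=0.3068\ldots$&$\pi$\\
\hline
\end{tabular}
\end{center}

\begin{theorem}\label{main}
Let $q\in\{2,3,4\}$.
\begin{itemize}
\item[\rm(i)] If $n\to\infty$ and $d/n\to\delta_q$, then $D_q(n,d)=q^{n/2+o(n)}$.
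\item[\rm(ii)] There is an $\eps>0$ such that $B_q(n,d)\le q^{(1/2-\eps)n}$ for all large $n$ and all $d\ge(\delta_q-\eps)n$.
\end{itemize}
Hence $B_q(n,d)/D_q(n,d)$ is exponentially small for $d/n$ in an open interval around $\delta_q$.
\end{theorem}

The proof has two parts. Let $P$ be the weight polynomial of a solution of Delsarte's program with $d/n$ close to $\delta_q$. The first part (Sections \ref{curve} and \ref{stab}) shows that if the solution is nearly optimal, then $P$ shows almost no cancellation on any arc of a certain curve in the complex plane. This curve ends in the points $e^{\pm i\theta_q}$. At those points the $q\times q$ matrix with $1$ on the diagonal and $e^{\pm i\theta_q}$ elsewhere is a complex Hadamard matrix. The second part (Section \ref{quad}) uses this to show that if $P$ comes from a feasible $x$, then it has exponential cancellation near the ends of the curve.

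Hadamard matrices of this shape exist only for $q\le4$, and we have no result for $q\ge5$ or for distances far from $\delta_q$. We have not computed $\eps$; the value given by the proof is very small.

\subsection{Comparison with earlier bounds}

The asymptotic bounds of McEliece, Rodemich, Rumsey, and Welch [13] for binary codes were recently improved by OpenAI [14], Alrabiah and Guruswami [1], and Gay, Jeronimo, and Liu [7]. Salmon [16,17] then determined the exponent of $D_2(n,d)$ at every relative distance. In particular, Theorem \ref{main}(i) for $q=2$ is due to him [16]. All these improvements are captured by Delsarte's program, so Theorem \ref{main}(ii) goes beyond them near $\delta_2$. For nonbinary asymptotic bounds see Ben-Haim and Litsyn [3].

Semidefinite bounds based on triples were introduced by Schrijver [18] and Gijswijt, Schrijver, and Tanaka [9], and bounds based on quadruples by Gijswijt, Mittelmann, and Schrijver [8] and in [11]. Their asymptotic behaviour has remained open; see the discussion in [4,5]. To our knowledge, Theorem \ref{main} is the first result showing that a fixed level of such a hierarchy for codes has a smaller exponent than the Delsarte bound. It cannot be deduced from any upper bound on $A_q(n,d)$, because $B_q(n,d)$ is a relaxation. It also applies to the bound of [8], which has more constraints.

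For linear codes there are hierarchies of linear programs, due to Coregliano, Jeronimo, and Jones [4] and Loyfer and Linial [12]. The dual solutions constructed in [5] match the bound of [13] to leading order at low rate. In Section \ref{lin} we show that a fixed level of the hierarchy of [12] beats the optimum of Delsarte's program exponentially.

Several ingredients come from elsewhere. The lower bound in Section \ref{low} extends Salmon's half-disk argument [16] to $q=3,4$. The use of a strip between a function and its Fourier transform follows [14, Chapter 1], and saddle points were applied to weight enumerators by Rains [15]. The parametrization in Section \ref{curve} is Baxter's [2] for the critical Potts model. The double Cauchy--Schwarz step in Section \ref{quad} is the usual passage from a correlation to a count of additive quadruples.

\section{Preliminaries on weight polynomials}\label{prel}

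We collect the standard facts on Delsarte's program [6] in the form that we need. Put
\[
\delta:=\delta_q,\qquad \lambda:=1-1/q,\qquad \rho:=1/(1+\sqrt q).
\]
For $Z=(X,Y)\in\oC^2$ and $0\le w\le n$, define
\[
Z^{[w]}:=X^{n-w}Y^w,\qquad
\widehat Z:=\frac{(X+(q-1)Y,\ X-Y)}{\sqrt q},\qquad
\|Z\|:=\frac{|X|+(q-1)|Y|}{\sqrt q}.
\]
The map $Z\mapsto\widehat Z$ is an involution that fixes $(1,\rho)$. We normalize the Fourier transform $f\mapsto\widehat f$ on $\oF_q^n$ to be unitary. It takes the function $v\mapsto Z^{[|v|]}$ to $v\mapsto\widehat Z^{[|v|]}$.

A homogeneous polynomial $P$ of degree $n$ has two expansions,
\begin{equation}\label{two}
P(Z)=\sum_{w=0}^nP_wZ^{[w]}=\sum_{j=0}^nP^*_j\widehat Z^{[j]}.
\end{equation}
We call $P$ a {\em Delsarte polynomial} if all $P_w$ and $P^*_j$ are nonnegative, $P_0=1$, and $P_w=0$ for $0<w<d$. Then $D_q(n,d)$ is the maximum of $P(1,1)=q^{n/2}P^*_0$. By linear programming duality,
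\begin{equation}\label{dual}
D_q(n,d)=\min_f\ q^{n/2}f(0)/\widehat f(0),
\end{equation}
where $f(v)$ is real and depends only on $|v|$, with $\widehat f\ge0$, $\widehat f(0)>0$, and $f(v)\le0$ for $|v|\ge d$.

Call an $\oF_q^n\times\oF_q^n$ matrix $R$ {\em admissible} if it is positive semidefinite, has nonnegative entries, and $R_{u,v}=0$ for $0<|u-v|<d$. If $R\ne0$ is admissible, then $(\tr R)^{-1}\sum_{u,v}R_{u,v}Z^{[|u-v|]}$ is a Delsarte polynomial. Every Delsarte polynomial $P$ arises from an $R$ with unit diagonal whose entries depend only on $|u-v|$. That $R$ dominates $q^{-n}P(1,1)$ times the all-one matrix in the semidefinite order. Restricting it to the words ending in $n-n'$ zeros gives
\begin{equation}\label{short}
D_q(n',d)\ge q^{n'-n}D_q(n,d)\qquad(n'\le n).
\end{equation}

Finally, let $D'=D'_q(n,d)$ be the maximum of $P(1,\rho)$ over all Delsarte polynomials. For admissible $R$,
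\begin{equation}\label{Da}
\sum_{u,v}R_{u,v}\,\rho^{|u-v|}\le D'\tr R.
\end{equation}
As $P(1,\rho)=\sum_jP_j^*\rho^j$, every Delsarte polynomial satisfies
\begin{equation}\label{Db}
|P(Z)|\le D'\,|\widehat X|^n\qquad\text{if $\widehat Z=(\widehat X,\widehat Y)$ and $|\widehat Y|\le\rho|\widehat X|$.}
\end{equation}

\section{An inequality from quadruples}\label{quad}

Let $x$ be feasible, with $S:=\sum_vx(\{v\})>0$. The matrix $(x(\{u,v\}))_{u,v}$ is admissible and has trace $S$. Let $P$ be its Delsarte polynomial. The rows of $M(x)$ indexed by $\emptyset$ and the singletons give $\sum_{u,v}x(\{u,v\})\ge S^2$, that is,
\begin{equation}\label{S}
S\le P(1,1).
\end{equation}

\begin{proposition}\label{key}
There are $c>0$ and a neighbourhood of $e^{i\theta_q}$, both depending only on $q$, such that for all $z=re^{i\theta}$ in this neighbourhood (with $\theta$ near $\theta_q$),
\[
|P(1,z)|^4\le (D')^3\Big(\frac{(1+(q-1)r)^4+(q-1)(1-r)^4}{q^2}-c(\theta-\theta_q)^2\Big)^n.
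\]
\end{proposition}

\begin{proof}
Write $x(a,b,\ldots)$ for $x(\{a,b,\ldots\})$. Take a variable $y_v$ for each word $v$, and define a linear functional $L$ on polynomials of degree at most $4$ by $L(y_ay_b\cdots):=x(a,b,\ldots)$. By \eqref{feas}(iii), $L(g\bar g)\ge0$ for each complex polynomial $g$ of degree at most $2$.

Put $f_v:=\sum_az^{|a-v|}y_a$. Then $S\,P(1,z)=\sum_vL(y_v\cdot y_vf_v)$. The Cauchy--Schwarz inequality gives
\[
S^2|P(1,z)|^2\le S\sum_vL(y_v|f_v|^2),\qquad
\Big(\sum_vL(y_v|f_v|^2)\Big)^2\le S\sum_vL(|f_v|^4).
\]
Define $\varphi:\oF_q\to\oC$ by $\varphi(0):=1$ and $\varphi(v):=z$ for $v\ne0$. Let $T$ be the symmetric $\oF_q^2\times\oF_q^2$ matrix with
\[
T_{(a,b),(a',b')}:=\Big|\sum_{v\in\oF_q}\varphi(a-v)\,\overline{\varphi(b-v)}\;\overline{\varphi(a'-v)}\,\varphi(b'-v)\Big|.
\]
Expanding $|f_v|^4$ and using $x\ge0$, we obtain
\begin{equation}\label{cs}
S\,|P(1,z)|^4\le\sum_{a,b,a',b'\in\oF_q^n}x(a,b,a',b')\,(T^{\otimes n})_{(a,b),(a',b')}.
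\end{equation}

We next replace $T$ by a matrix to which \eqref{Da} applies. For $u,u'\in\oF_q$ put
\[
N_{u,u'}:=q^{-1/2}\sum_{a'\in\oF_q}T_{(a,a+u),(a',a'+u')},
\]
which does not depend on $a$. Let $T'_{(a,a+u),(a',a'+u')}$ be $N_{u,u'}$ if $a=a'$ and $\rho N_{u,u'}$ otherwise.

Suppose first that $z=e^{i\theta_q}$. Then $\varphi(v)$ equals $i^{v}$ (with $v\in\{0,1\}$), $e^{2\pi iv^2/3}$, or $(-1)^{v^3}$, for $q=2,3,4$ respectively. In each case $v\mapsto\varphi(a-v)\overline{\varphi(b-v)}$ is a unimodular multiple of an additive character, and $b-a$ and this character determine each other. So the entry of $T$ is $q$ if $b-a=b'-a'$ and $0$ otherwise, and $N=q^{3/2}I$.

For every $z$, both $T$ and $T'$ preserve the space $W$ of vectors whose entry at $(a,a+u)$ depends only on $u$. Both act on $W$ as $\sqrt q\,N$, since $1+(q-1)\rho=\sqrt q$. At $z=e^{i\theta_q}$, the matrix $T$ vanishes on $W^\perp$, while $T'$ acts there as the scalar $(1-\rho)q^{3/2}$. Hence for $z$ near $e^{i\theta_q}$, the matrices $N$ and $T'$ are positive definite and $-T'\preceq T\preceq T'$. This implies $T^{\otimes n}\preceq(T')^{\otimes n}$. As $(x(a,b,a',b'))$ is positive semidefinite, we may replace $T$ by $T'$ in \eqref{cs}. The right-hand side becomes
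\[
\sum_{a,a'}\rho^{|a-a'|}R_{a,a'},\qquad\text{where}\quad
R_{a,a'}:=\sum_{u,u'}(N^{\otimes n})_{u,u'}\,x(a,a+u,a',a'+u').
\]
The matrix $R$ is admissible, because $N$ is positive semidefinite and nonnegative. By \eqref{Da} the sum is at most
\[
D'\sum_a\sum_{u,u'}(N^{\otimes n})_{u,u'}\,x(a,a+u,a+u').
\]
Near $e^{i\theta_q}$ we have $N_{u,u'}\le\rho\sqrt{N_{u,u}N_{u',u'}}$ for distinct $u,u'\in\oF_q$. For fixed $a$, the matrix $(x(a,a+u,a+u'))_{u,u'}$ is admissible, and it stays so after scaling its rows and columns by the numbers $\sqrt{(N^{\otimes n})_{u,u}}$. So \eqref{Da} bounds the last expression by
\[
(D')^2\sum_{a,u}(N^{\otimes n})_{u,u}\,x(a,a+u)=(D')^2\,S\,P(N_{0,0},N_{1,1}).
\]
Here we used that $N_{u,u}=N_{1,1}$ for all $u\ne0$, as $\varphi$ is invariant under scaling. Since $N_{0,0}/N_{1,1}$ is close to $1$, \eqref{Db} applies. We conclude that $|P(1,z)|^4\le(D')^3K^n$, where
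\[
K:=q^{-1/2}\sum_uN_{u,u}=\frac1q\sum_{u,h\in\oF_q}\Big|\sum_{v\in\oF_q}\varphi(v)\,\overline{\varphi(v+u)}\;\overline{\varphi(v+h)}\,\varphi(v+u+h)\Big|.
\]

If $\varphi$ is replaced by $|\varphi|$, this expression equals $q^{-2}\big((1+(q-1)r)^4+(q-1)(1-r)^4\big)$, by Fourier inversion. It remains to improve the triangle inequality. Take $u=h=1$. The terms with $v=-1$ and $v=0$ have modulus near $1$. Their arguments differ by $4\theta$ if $q$ is even and by $3\theta$ if $q=3$. Modulo $2\pi$ this is $4(\theta-\theta_q)$, respectively $3(\theta-\theta_q)$. So we gain at least a constant times $(\theta-\theta_q)^2$.
\end{proof}

\section{A curve of evaluation points}\label{curve}

We construct a holomorphic curve $Z(s)$ on the strip $\Sigma:=\{s\in\oC\mid0\le\re s\le1\}$ that satisfies $\|Z\|=1$ on the left edge and $\|\widehat Z\|=1$ on the right edge. In Section \ref{cont} we find contours on which the monomials $Z(s)^{[w]}$ are small. In Section \ref{low} we derive the lower bound in Theorem \ref{main}(i). We write $s=\sigma+it$.

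\subsection{Definition and first properties}

Put $\beta:=(\pi-\theta_q)/2$, so that $2\cos\beta=\sqrt q$, and $\gamma:=\beta/\sin2\beta$. For $q=4$, formulas involving $\beta$ are read as limits for $\beta\to0$. Define
\[
\zeta(s):=\frac{\sin\beta(1-s)}{\sin\beta(1+s)},\qquad
k(s):=\zeta+\frac1\zeta+q-2=\frac{2\sin^22\beta}{\cos2\beta s-\cos2\beta}.
\]
(For $q=4$: $\zeta=(1-s)/(1+s)$, $k=4/(1-s^2)$, $\gamma=\frac12$.) Direct calculation gives
\begin{equation}\label{zeta}
\frac{\zeta'}{\zeta}=-\gamma k,\qquad
\zeta(1-s)=\frac{1-\zeta}{1+(q-1)\zeta},\qquad
k(1-s)=\frac{q\zeta k}{(1-\zeta)(1+(q-1)\zeta)}.
\end{equation}
On the imaginary axis, $k>0$ and $|\zeta|=1$. Moreover, $\zeta\to e^{\mp i\theta_q}$ as $t\to\pm\infty$.

In the Appendix (Section \ref{app}) we give an explicit even function $\omega$, holomorphic for $|\re s|<2$ and real on the real axis, with $\omega(0)=\delta$ and $\omega(1)=0$. The function $\eta:=\lambda-\omega$ has the following properties:
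\begin{equation}\label{eta}
\begin{array}{l}
\text{(a) $\eta(s)k(s)+\eta(1-s)k(1-s)=\frac\lambda q\,k(s)k(1-s)$,}\\[1mm]
\text{(b) $\eta(it)>0$ for all real $t$,}\\[1mm]
\text{(c) $\eta\to0$ as $|t|\to\infty$, uniformly for $|\sigma|\le\frac32$,}\\[1mm]
\text{(d) $\eta(it)^2=o\big(\int_t^\infty k(it')\,dt'\big)$ as $t\to\infty$.}
\end{array}
\end{equation}
For $-1<\re s<2$ define the holomorphic functions
\[
p(s):=\exp\Big(\gamma\int_0^s\omega k\Big),\qquad
\xi:=(p,\,p\zeta),\qquad
Z=(X,Y):=\frac{\sqrt q}{p}\Big(1-\omega,\ \frac{\omega}{(q-1)\zeta}\Big),
\]
and put $z:=Y/X$.

\begin{lemma}\label{prop}
\begin{itemize}
\item[\rm(i)] $\widehat{\xi(s)}=\xi(1-s)$ and $\widehat{Z(s)}=Z(1-s)$. Moreover, $X'/X=-\omega z'/z$.
\item[\rm(ii)] $\im\omega<0$ for $0<\sigma\le1$ and $t>0$.
\item[\rm(iii)] On the imaginary axis, $|p|=\|Z\|=1$. As $t$ goes from $0$ to $\infty$, the quantities $\omega(it)$, $|z(it)|$, and $\arg z(it)$ increase strictly, to $\lambda$, $1$, and $\theta_q$ respectively.
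\item[\rm(iv)] $X$ and $Y$ are bounded and bounded away from $0$ on a strip slightly wider than $\Sigma$. As $|t|\to\infty$, $|X|\to q^{-1/2}$ and $|z|\to1$.
\item[\rm(v)] On $[0,1]$, the functions $X$, $z$, $z'$ are positive, and $X$ decreases strictly to $X(1)=1$. Moreover, $\omega'<0$ on $(0,1]$, $z(\frac12)=\rho$, and $z(1)<1$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) By \eqref{zeta}, the first identity says that $p(1-s)/p(s)=(1+(q-1)\zeta)/\sqrt q$. Both sides equal $1$ at $s=\frac12$. By \eqref{eta}(a) and \eqref{zeta}, the logarithmic derivative of the left side is
\[
-\gamma\lambda\big(k(s)+k(1-s)-k(s)k(1-s)/q\big)=-\gamma k\,\frac{(q-1)\zeta}{1+(q-1)\zeta},
\]
which is that of the right side.

The bilinear form $\langle(a,b),(a',b')\rangle:=aa'+(q-1)bb'$ is invariant under $Z\mapsto\widehat Z$. The definitions give $\langle Z,\xi\rangle=\sqrt q$ and $\langle Z,\xi'\rangle=0$. These two equations determine $Z$, so the second identity follows from the first. They also give $\langle Z',\xi\rangle=0$, that is,
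\begin{equation}\label{stat}
(1-\omega)X'/X+\omega Y'/Y=0.
\end{equation}
This is the last assertion of (i).

(ii) The function $\im\eta$ is bounded and harmonic on the upper half of $\Sigma$, and vanishes on both axes. For $s=1+it$ with $t>0$ we have $\im(1/k(s))<0$. Hence
\[
\eta(s)=k(-it)\big(\lambda/q-\eta(-it)/k(s)\big)
\]
has positive imaginary part, by \eqref{eta}(b). Now use the maximum principle.

(iii) By (ii), Hopf's lemma, and the Cauchy--Riemann equations, $\omega(it)$ is strictly increasing for $t>0$, and $\omega'<0$ on $(0,1)$. The rest of (iii) follows from the definitions, since $\omega k$ is real on the imaginary axis.

(iv) By the above, $\omega\ne1$ on $\Sigma$, and $\omega=0$ only at $s=1$. By (i), $Z(1)=\widehat{Z(0)}=(1,1-\delta/\lambda)$. So $X$ and $Y$ have no zeros on $\Sigma$. As $k$ is integrable on vertical lines for large $|t|$, the function $p$ has limits of modulus $1$ as $t\to\pm\infty$. With \eqref{eta}(c) this gives (iv).

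(v) Since $Y(1)\ne0$ and $\zeta$ has a simple zero at $1$, we have $\omega'(1)\ne0$. For $t>0$ we have $\im z>0$ on the left edge by (iii). The same holds on the right edge, because $z(1-s)=(1-z(s))/(1+(q-1)z(s))$. The maximum principle and Hopf's lemma give $z'>0$ on $(0,1)$. As $\omega'(0)=0$, we have $z'(0)=-z(0)\zeta'(0)>0$, and $z'(1)>0$ follows from the formula for $z(1-s)$. That formula also gives $z(\frac12)=\rho$. Finally, $X$ is decreasing by (i).
\end{proof}

\subsection{Contours}\label{cont}

For $\alpha\in[0,1]$ put $m_\alpha:=\log X+\alpha\log z$, with the logarithms real on $[0,1]$. Then
\[
Z(s)^{[w]}=\exp(n\,m_{w/n}(s)),\qquad m_\alpha'=(\alpha-\omega)z'/z.
\]
For $\alpha\le\delta$, let $\sigma_\alpha\in[0,1]$ be the point with $\omega(\sigma_\alpha)=\alpha$. It minimizes $m_\alpha$ on $[0,1]$, and $m_\alpha''(\sigma_\alpha)>0$ if $\alpha<\delta$. Define
\[
\mu(\alpha):=
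\begin{cases}
m_\alpha(\sigma_\alpha)&\text{if $\alpha\le\delta$,}\\[1mm]
\displaystyle\max_{0<r\le1}\ \log\frac{\sqrt q\,r^\alpha}{1+(q-1)r}&\text{if $\alpha\ge\delta$.}
\end{cases}
\]
The maximum is attained only at $r_\alpha:=\min\{1,\alpha/((q-1)(1-\alpha))\}$. As $r_\delta=z(0)$, the two formulas agree at $\delta$, and $\mu$ is continuous. The second formula shows:
\begin{equation}\label{amgm}
\re m_\alpha(s)\le\mu(\alpha)+\log\|Z(s)\|\qquad\text{if $\alpha\ge\delta$ and $|z(s)|\le1$,}
\end{equation}
with strict inequality if $|z(s)|<z(0)$. Moreover,
\begin{equation}\label{murho}
\mu(\alpha)\ge\alpha\log\rho\qquad\text{for all $\alpha\in[0,1]$.}
\end{equation}
For $\alpha\ge\delta$, take $r=\rho$. On $[0,\delta]$, use that $\mu$ is concave and $\mu(0)=0$.

A {\em contour} is a piecewise smooth path from $-i\infty$ to $+i\infty$, symmetric in the real axis and vertical outside a compact set. For $\alpha\ge\delta$, let $\Gamma_\alpha$ be the imaginary axis. By \eqref{amgm}, $\re m_\alpha\le\mu(\alpha)$ on $\Gamma_\alpha$.

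\begin{lemma}\label{contour}
For each $\alpha\in[0,\delta)$ there is a contour $\Gamma_\alpha$ in $\Sigma$ that meets the real axis only at $\sigma_\alpha$, at a right angle, and satisfies $\re m_\alpha<\mu(\alpha)$ at all its other points and in the limit $|t|\to\infty$. As $\alpha\uparrow\delta$, the maximum of $\re s$ on $\Gamma_\alpha$ tends to $0$.
\end{lemma}

\begin{proof}
Let $\Gamma_0$ be the right edge. For $t\ne0$ we have $|X(1+it)|<\|Z(-it)\|=1$, since $X(1+it)$ is the first coordinate of $\widehat{Z(-it)}$ and $z(-it)$ is not positive.

Now let $\alpha>0$ and $r:=z(\sigma_\alpha)<1$. Consider the set of interior points of the upper half of $\Sigma$ with $|z|<r$. Let $\Omega$ be its component adjacent to the segment $(0,\sigma_\alpha)$. It is bounded, as $|z|\to1$. Starting at $\sigma_\alpha$, follow the boundary of $\Omega$ counterclockwise until it reaches the imaginary axis. This path consists of level arcs $|z|=r$ and possibly segments of the right edge.

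Along the level arcs $\arg z$ increases, so $d\log|X|=\im\omega\cdot d\arg z<0$ by Lemma \ref{prop}(i)(ii). On the right edge, $|X|\le1<X(\sigma_\alpha)$. So after the starting point we have $|X|<X(\sigma_\alpha)$ and $|z|\le r$, and hence $\re m_\alpha<\mu(\alpha)$. Continue up the imaginary axis, where $d\re m_\alpha=(\alpha-\omega)\,d\log|z|<0$. Reflect to obtain the lower half.

Since $z'(0)>0$ and $|z(it)|>z(0)$ for $t\ne0$, the minimum of $|z|$ on any small half circle around $0$ in $\Sigma$ exceeds $z(0)$. For $\alpha$ close to $\delta$ it also exceeds $r$, and then $\Omega$ lies inside that half circle.
\end{proof}

\subsection{The lower bound for Delsarte's program}\label{low}

\begin{proposition}\label{lower}
If $0<\delta'<\delta$, then $D_q(n,d)\ge q^{n/2}$ for all large $n$ and all $d\le\delta'n$.
\end{proposition}

\begin{proof}
Let $f$ be as in \eqref{dual}, and put $m:=\max\{\|f\|_1,\|\widehat f\|_1\}$. For $\xi\in\oC^2$ define
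\[
F(\xi)=\sum_wF_w\xi^{[w]}:=\sum_vf(v)\xi^{[|v|]}=\sum_v\widehat f(v)\widehat\xi^{\,[|v|]}.
\]
By Lemma \ref{prop}(i)(iii), $|F(\xi(s))|\le m$ on both edges of $\Sigma$, and hence on $\Sigma$.

The function $\zeta$ is a M\"obius transform of $e^{2i\beta s}$ (of $s$ if $q=4$). It maps $\Sigma$ bijectively onto the region
\[
\Delta:=\{\zeta\mid|\zeta|\le1,\ 2\re\zeta+(q-2)|\zeta|^2\ge0\}
\]
with $e^{\pm i\theta_q}$ removed, and it reverses the sign of the imaginary part. Put $U(\zeta(s)):=-\log|p(s)|$. Then $|F(1,\zeta)|\le me^{nU(\zeta)}$ on $\Delta$, and $U=0$ on the unit circle. Since $-\zeta\,d\log p/d\zeta=\omega$, we have $U'(1)=\delta$ along the real axis. By Lemma \ref{prop}(ii), $U(re^{i\theta})$ is nonincreasing in $|\theta|$ on $\Delta$.

The rest of the unit disk lies in the left half plane, and $\Delta$ contains the right half disk. On the boundary of that rest we therefore have $|F(1,\zeta)|\le me^{nU(-\bar\zeta)}$, and the maximum principle extends this to its interior. Thus $|F(1,\zeta)|\le me^{nU(|\zeta|)}$ on the whole disk.

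Choose $r<1$ with $U(r)<\delta'\log r$. By Cauchy's estimate on $|\zeta|=r$, we get $\sum_{w<d}|F_w|<m/2$ for large $n$. Since $\sum_wF_w>0$ and $F_w\le0$ for $w\ge d$, it follows that $\|f\|_1<m$. Hence $q^{n/2}\widehat f(0)\le\|f\|_1<\|\widehat f\|_1=q^{n/2}f(0)$.
\end{proof}

\section{Nearly optimal solutions of Delsarte's program}\label{stab}

In this section we prove that $P(Z(it))$ cannot be small on an interval unless $P$ is far from optimal. Let $E\subset(0,\infty)$ be a compact interval of positive length with $|X(it)|<1$ for $t\in E$.

\begin{proposition}\label{stability}
For every $\eps>0$ there is a $c>0$ such that, if $n>1/c$ and $d\ge(\delta-c)n$, every Delsarte polynomial satisfies
\begin{itemize}
\item[\rm(i)] $P(1,\rho)\le e^{\eps n}$, and $|P(Z(it))|\le e^{\eps n}$ for $t\in E$;
\item[\rm(ii)] $q^{-n/2}P(1,1)\le e^{-cn}+e^{\eps n}\max_{t\in E}|P(Z(it))|$.
\end{itemize}
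\end{proposition}

We first normalize the coefficients in \eqref{two}. Then we compare the large weights in one expansion with the small weights in the other (Section \ref{large}), and bound the small weights by a saddle point argument (Section \ref{small}). The proof is completed in Section \ref{concl}.

\subsection{Normalized coefficients}

Fix a sequence of Delsarte polynomials with $n\to\infty$ and $d\ge(\delta-o(1))n$. The {\em rate} of a quantity depending on the term of the sequence is the upper limit of $\frac1n\log|\cdot|$.

For $\alpha\in[0,1]$, let $a(\alpha)$ be the largest limit point of $\frac1n\log P_w+\mu(\alpha)$, over all subsequences and all choices of $w$ with $w/n\to\alpha$. Define $b(\alpha)$ in the same way from $P^*_j$. Both functions are upper semicontinuous, with values in $[-\infty,\infty)$. We have $a(0)=0$ and $a=-\infty$ on $(0,\delta)$. Put
\[
\nu:=\max\{\max a,\ \max b\}\ge0.
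\]
If $h$ is continuous on a closed interval $I$, then $\sum_{w/n\in I}P_we^{nh(w/n)}$ has rate at most $\max_I(a-\mu+h)$, and likewise for $P^*$ and $b$.

We shall move the terms of \eqref{two} to {\em their own contours}. By this we mean the following. Fix a finite set of values $\alpha$, and attach to each $w$ one of them that is close to $w/n$. Integrate $Z(s)^{[w]}$ along $\Gamma_\alpha$, and integrate $Z(1-s)^{[w]}$ along $1-\Gamma_\alpha$. On its contour, the monomial has modulus at most $\exp(n(\mu(w/n)+\eps'))$. Since $\log z$ is bounded and $\mu$ is continuous, $\eps'$ can be made arbitrarily small by taking the finite set dense enough. So it does not affect bounds on rates.

\subsection{Large weights}\label{large}

\begin{lemma}\label{transfer}
If $a(\alpha)=\nu$ for some $\alpha\ge\delta$, then $b(0)=\nu$. If $b(\alpha)=\nu$ for some $\alpha\ge\delta$, then $a(0)=\nu$.
\end{lemma}

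\begin{proof}
We use only that the coefficients are nonnegative, so by symmetry it suffices to prove the first statement. We claim that for each $\sigma\in(0,1)$,
\begin{equation}\label{afe}
\sum_{w>\omega(\sigma)n}P_wZ(\sigma)^{[w]}-\sum_{j<\omega(1-\sigma)n}P_j^*Z(1-\sigma)^{[j]}
\qquad\text{has rate at most $\nu$.}
\end{equation}
Multiply the identity $\sum_wP_wZ(s)^{[w]}-\sum_jP^*_jZ(1-s)^{[j]}=0$ by $e^{(s-\sigma)^2}/(2\pi i(s-\sigma))$, and integrate along $\re s=1$. Move each term to its own contour. The contour $\Gamma_{\alpha'}$ passes to the left of $\sigma$ if $\alpha'>\omega(\sigma)$, and $1-\Gamma_{\alpha'}$ does so if $\alpha'<\omega(1-\sigma)$. We can choose the attached values so that no contour contains $\sigma$, and exactly the terms in \eqref{afe} cross the pole. Their residues add up to \eqref{afe}, and the remaining integrals have rate at most $\nu$. This proves the claim.

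Put $V_r:=\sqrt q\,(1,r)/(1+(q-1)r)$. Then $\widehat{V_r}=(1,\hat r)$ with $\hat r:=(1-r)/(1+(q-1)r)$, and $Z(\sigma)=X(1-\sigma)V_{z(\sigma)}$. We distinguish three cases.

{\em Case 1: $r_\alpha>\rho$.} For $r=r_\alpha$, the number $P(V_r)=\sum_jP_j^*\hat r^j$ has rate at least $a(\alpha)=\nu$. As $\hat r<\rho$, \eqref{murho} shows that only the terms with $j/n\to0$ can reach this rate. So $b(0)=\nu$.

In the other two cases we choose $\sigma\in(0,\frac12]$ with $m_\alpha(\sigma)>\mu(\alpha)$. The first sum in \eqref{afe} then has rate at least $\nu+m_\alpha(\sigma)-\mu(\alpha)>\nu$, and hence so has the second. Thus there is an $\alpha'\le\omega(1-\sigma)$ with
\begin{equation}\label{match}
b(\alpha')+m_{\alpha'}(1-\sigma)-\mu(\alpha')\ge\nu+m_\alpha(\sigma)-\mu(\alpha).
\end{equation}

{\em Case 2: $\alpha>\delta$ and $r_\alpha\le\rho$.} Take $\sigma$ with $z(\sigma)=r_\alpha$. Then $m_\alpha(\sigma)-\mu(\alpha)=\log X(1-\sigma)>0$. Since $\sigma_{\alpha'}\ge1-\sigma$ and $z$ is increasing,
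\[
m_{\alpha'}(1-\sigma)-\mu(\alpha')\le\log X(1-\sigma)-\log X(\sigma_{\alpha'}).
\]
So \eqref{match} gives $b(\alpha')\ge\nu+\log X(\sigma_{\alpha'})$. This forces $\alpha'=0$ and $b(0)=\nu$.

{\em Case 3: $\alpha=\delta$.} Any $\sigma\in(0,\frac12]$ can be used, as $m_\delta$ is strictly increasing on $[0,1]$. Let $\sigma\downarrow0$. Then $\alpha'\to0$, and \eqref{match} gives $b(\alpha')\ge\nu-o(1)$. By upper semicontinuity, $b(0)=\nu$.
\end{proof}

\subsection{Small weights}\label{small}

Write $P^+(Z):=P(Z)-X^n$.

\begin{lemma}\label{saddle}
Suppose that one of the following holds:
\begin{itemize}
\item[\rm(A)] $\nu>0$, and $b<\nu$ on $[\delta,1]$;
\item[\rm(B)] $\max_{t\in E}|P^+(Z(it))|$ has rate less than $\nu$.
\end{itemize}
Then $b<\nu$ on $[0,\delta)$.
\end{lemma}

\begin{proof}
Fix $\alpha_0\in[0,\delta)$. Put $E^*:=\{1\pm it\mid1\le t\le2\}$ in case (A), and $E^*:=\{\pm it\mid t\in E\}$ in case (B).

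{\em Step 1: a multiplier.} We need a function $g$ that is holomorphic and bounded for $-\frac14<\re s<\frac54$, real on the real axis, and has limits as $t\to\pm\infty$, such that
\begin{equation}\label{g}
\begin{array}{l}
\text{$g(0)=0$,\quad $g'(0)>0$,\quad $g''(0)>0$,\quad and $g(1-\sigma_{\alpha_0})>0$ if $\alpha_0>0$;}\\[1mm]
\text{$\re g<0$ on the closure of $\partial\Sigma\setminus E^*$ except at $0$, and also at infinity.}
\end{array}
\end{equation}
The map $h(s):=\tan\frac\pi2(\frac12-s)$ takes $\Sigma$ onto the closed unit disk minus $\pm i$, with $h(0)=1$. On the unit circle take the function $e^{i\vartheta}\mapsto\cos\vartheta-1$, and add a large multiple of a smooth, even, nonnegative bump supported in the interior of $h(E^*)$. The harmonic extension has positive inner normal derivative at $1$. It is positive at $h(1-\sigma_{\alpha_0})$ if $\alpha_0>0$. A long partial sum of its Fourier series is the real part of a real polynomial $G$, and approximates it in $C^2$ on the closed disk. Then $g:=G(h)-G(1)$ satisfies \eqref{g}.

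Next fix $\alpha_1\in(\alpha_0,\delta)$ close to $\delta$. In case (A) we require $b<\nu$ on $[\alpha_1,1]$. In case (B) we require that $\re g$ is at most a fixed negative number on all contours $1-\Gamma_\alpha$ with $\alpha\ge\alpha_1$. This is possible by the last assertion of Lemma \ref{contour}.

Let $\tau>0$ be small and independent of $n$. Put
\[
\psi(s):=\exp(s^2+n\tau g(s)),\qquad I_j:=\frac1i\int_{\re s=1/2}Z(1-s)^{[j]}\psi(s)\,ds.
\]
Integrating \eqref{two} against $\psi$ gives
\begin{equation}\label{ident}
\sum_{j\le\alpha_1n}P_j^*I_j=\frac1i\int P^+(Z(s))\psi\,ds+\frac1i\int\Big(X(s)^n-\sum_{j>\alpha_1n}P^*_jZ(1-s)^{[j]}\Big)\psi\,ds.
\end{equation}

{\em Step 2: the left-hand side.} For $\alpha\in[0,\alpha_1]$, the phase $m_\alpha(1-s)+\tau g(s)$ has a real critical point $1-\sigma_\alpha+O(\tau)$ with positive second derivative. Its value there is
\[
\Phi(\alpha)=\mu(\alpha)+\tau g(1-\sigma_\alpha)+O(\tau^2).
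\]
By Lemma \ref{contour}, each $\alpha^*\in[0,\alpha_1]$ has the following property. For $(\alpha,\tau)$ near $(\alpha^*,0)$, the contour $1-\Gamma_{\alpha^*}$ can be changed near the real axis so that it passes vertically through the critical point, and the real part of the phase has a strict global maximum there. Finitely many such neighbourhoods cover $[0,\alpha_1]$. So for small $\tau$, Laplace's method shows that $I_j$ is {\em positive} and equal to $\exp(n\Phi(j/n)+o(n))$, uniformly for $j\le\alpha_1n$, once $n$ is large.

Note that $\Phi(0)=O(\tau^2)$. By \eqref{g}, $\Phi(\alpha_0)-\mu(\alpha_0)\ge\Phi(0)$ for small $\tau$. Hence the left-hand side of \eqref{ident} has rate at least $b(\alpha_0)+\Phi(0)$. It remains to show that both integrals have rate less than $\nu+\Phi(0)$.

{\em Step 3: the second integral.} Move $X(s)^n$ to the right edge, where $|X|\le1$, and move the other terms to their own contours $1-\Gamma_\alpha$ with $\alpha\ge\alpha_1$. In case (A) the rate is at most $\max\{0,\max_{[\alpha_1,1]}b\}+O(\tau)$. In case (B) it is at most $\nu-c_1\tau$, with $c_1>0$ independent of $\tau$. For small $\tau$, both are less than $\nu+\Phi(0)$.

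{\em Step 4: the first integral.} Let $s_\tau$ be the critical point for $\alpha=0$. Then $s_\tau=O(\tau)$, and $s_\tau<0$ because $g'(0)>0$. Hence $z(s_\tau)<z(0)$.

Put $H(s):=\log\|Z(s)\|$. On the imaginary axis, $H=0$ and $|X|:(q-1)|Y|=(1-\omega):\omega$. So by \eqref{stat} the gradient of $H$ vanishes there too. Near $0$, therefore, $H$ is $\sigma^2$ times a real analytic function. For real $s$ near $0$ we have $H(s)=m_0(1-s)$.

Fix $t_1\in(0,\min E)$, independent of $\tau$, so small that $\partial_t^2\re g(it)<0$ for $|t|\le t_1$. Integrate along the imaginary axis for $|t|\ge t_1$, and in between along the three segments joining $-it_1$, $s_\tau-it_1$, $s_\tau+it_1$, and $it_1$. For small $\tau$ we have $|z|\le1$ on this contour. All weights in $P^+$ are at least $(\delta-o(1))n$. So the integrand on any part of the contour has rate at most
\[
\nu+\sup_s\ \max_{\alpha\ge\delta}\big(\re m_\alpha(s)-\mu(\alpha)+\tau\re g(s)\big).
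\]
By \eqref{amgm}, the expression in parentheses is at most $H+\tau\re g$.

On the vertical segment, $H+\tau\re g$ is even in $t$. It is strictly concave, since $\partial_t^2H=O(\tau^2)$. So its maximum is $\Phi(0)$, attained only at $s_\tau$. At that point \eqref{amgm} is strict for all $\alpha\ge\delta$. By compactness, this segment contributes a rate less than $\nu+\Phi(0)$.

On the horizontal segments, and on the imaginary axis outside $E^*$, we have $H+\tau\re g\le-c_2\tau$ with $c_2>0$ independent of $\tau$. This is less than $\Phi(0)$ for small $\tau$.

In case (B) there remains $E^*$. As $P$ has real coefficients, the integrand there has rate at most that in (B) plus $O(\tau)$. Again this is less than $\nu+\Phi(0)$ for small $\tau$.
\end{proof}

\subsection{Proof of Proposition \ref{stability}}\label{concl}

We first show that $\nu=0$ for every sequence as above. Suppose $\nu>0$. Then $a(0)<\nu$, so $b<\nu$ on $[\delta,1]$ by Lemma \ref{transfer}. By Lemma \ref{saddle}(A), $b<\nu$ on all of $[0,1]$. By Lemma \ref{transfer} again, $a<\nu$ on $[\delta,1]$, and hence on $[0,1]$. This contradicts the definition of $\nu$.

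If the proposition fails, then there is a sequence of counterexamples with $c\to0$, and we may assume that the same part fails for all of them. Since $\nu=0$, the numbers $P(1,\rho)$ and $\max_{t\in E}|P(Z(it))|$ have rate at most $0$, by \eqref{murho} and \eqref{amgm}. So (i) does not fail.

If (ii) fails, then $P_0^*>e^{-cn}$, so $b(0)=0=\nu$. Moreover, $\max_{t\in E}|P(Z(it))|<e^{-\eps n}P^*_0$ has rate at most $-\eps$. As $|X(it)|<1$ on $E$, condition (B) of Lemma \ref{saddle} holds. This gives $b(0)<\nu$, a contradiction. \qed

\section{Proof of Theorem \ref{main}}

(i) We have $P(1,1)=q^{n/2}P_0^*\le q^{n/2}P(1,\rho)$, so Proposition \ref{stability}(i) gives the upper bound. For the lower bound, let $\delta'<\delta$ and $n^+:=\max\{n,\lceil d/\delta'\rceil\}$. By \eqref{short} and Proposition \ref{lower}, $D_q(n,d)\ge q^{n-n^+/2}$ for large $n$. Now let $\delta'\uparrow\delta$.

(ii) For $t>0$ write $z(it)=re^{i\theta}$. Then
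\[
|X(it)|=\frac{\sqrt q}{1+(q-1)r},\qquad
\frac{1-r}{1+(q-1)r}=\frac{\eta(it)}\lambda,\qquad
\theta_q-\theta=\gamma\int_t^\infty k(it')\,dt'.
\]
Let $P$ come from an optimal $x$ as in Section \ref{quad}. For large $t$, Proposition \ref{key} gives
\[
|P(Z(it))|^4\le(D')^3\Big(1+(q-1)\frac{\eta(it)^4}{\lambda^4}-c\,|X(it)|^4(\theta_q-\theta)^2\Big)^n.
\]
By \eqref{eta}(d), $\eta(it)^4=o((\theta_q-\theta)^2)$. So we can fix an interval $E=[t_0,t_0+1]$ and an $\eps>0$, depending only on $q$, such that on $E$ we have $|X(it)|<1$ and the expression in parentheses is at most $e^{-11\eps}$.

Let $c'$ be the constant of Proposition \ref{stability} for this $E$ and $\eps$, and let $n>1/c'$ and $d\ge(\delta-c')n$. By part (i) of that proposition, $D'\le e^{\eps n}$. Hence $|P(Z(it))|\le e^{-2\eps n}$ for $t\in E$. By \eqref{S} and part (ii),
\[
B_q(n,d)\le P(1,1)\le q^{n/2}(e^{-c'n}+e^{-\eps n}).
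\]
This proves (ii). The last assertion of the theorem follows from (i) and (ii). \qed

\section{The linear programming hierarchy for linear codes}\label{lin}

In this section $q=2$. We recall the hierarchy of Loyfer and Linial [12], in the formulation of [5]. Let $\FF_\ell$ be the cone of real functions $f$ on $(\oF_2^n)^\ell$ with the following two properties. First, $f(v_1,\ldots,v_\ell)=0$ if the span of the $v_i$ contains a nonzero word of weight less than $d$. Second, after any invertible linear change of the $\ell$ arguments, the Fourier transform of $f$ in any subset of the arguments (possibly empty) is nonnegative.

Let $L_\ell(n,d)$ be the maximum of $(\sum f)^{1/\ell}$ over $f\in\FF_\ell$ with $f(0)=1$. It bounds the size of linear codes of minimum distance at least $d$, and $L_1(n,d)=D_2(n,d)$.

\begin{theorem}
There are $\ell$ and $\eps>0$ such that $L_\ell(n,d)\le2^{(1/2-\eps)n}$ for all large $n$ and all $d\ge(\delta_2-\eps)n$.
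\end{theorem}

\begin{proof}
Consider the functionals $O(f):=f(0)$ and $W_Z(f):=\sum_vf(v)Z^{[|v|]}$ on $\FF_1$. If $f\in\FF_1$ and $f(0)=1$, then $Z\mapsto W_Z(f)$ is a Delsarte polynomial.

Split the $\ell$ arguments into blocks. By Farkas' lemma, a functional that is nonnegative on the cone of a block is, on the functions with the prescribed support, a nonnegative combination of values of partial Fourier transforms. So a tensor product of such functionals is nonnegative on $\FF_\ell$. Averaging $\bigotimes_i(\Lambda_i'\pm\Lambda_i)$ over the sign patterns with a given product, we obtain for real functionals:
\begin{equation}\label{tensor}
\text{if $|\Lambda_i|\le\Lambda_i'$ on the cone of each block, then $\big|\textstyle\bigotimes_i\Lambda_i\big|\le\bigotimes_i\Lambda'_i$ on $\FF_\ell$.}
\end{equation}

Let $E=[t_0,t_0+1]$ with $t_0$ large, and let $Z=(X,Y)$ and $Z'=(X',Y')$ be among the points $Z(\pm it)$ with $t\in E$. For $f\in\FF_2$ put $f_u(a):=f(a,a+u)$. Each $f_u$ belongs to $\FF_1$, and so does $u\mapsto f_u(0)$. By Parseval's identity,
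\[
(W_Z\otimes W_{Z'})(f)=\sum_{u,y}\widehat{f_u}(y)\prod_{i=1}^nT(u_i,y_i),
\]
where $\sqrt2\,T(0,y)=XX'+(-1)^yYY'$ and $\sqrt2\,T(1,y)=XY'+(-1)^yYX'$.

For $u\in\oF_2$ let $\tau_u:=\max_y|T(u,y)|$. As $Y/X$ and $Y'/X'$ are close to $\pm i$, the other value of $|T(u,y)|$ is at most $\rho\tau_u$, and $\tau_0/\tau_1$ is close to $1$. For every word $y_0$,
\[
\sum_y\widehat{f_u}(y)\rho^{|y+y_0|}=\sum_a(-1)^{a\cdot y_0}f_u(a)\rho^{|a|}\le D'f_u(0).
\]
Summing over $u$ and using \eqref{Db}, we get
\[
|(W_Z\otimes W_{Z'})(f)|\le(D')^2\big((\tau_0+\tau_1)/\sqrt2\big)^nf(0).
\]
The triangle inequality gives $(\tau_0+\tau_1)/\sqrt2\le\|Z\|\,\|Z'\|=1$. Equality would make $(Y/X)^2$ real, which Lemma \ref{prop}(iii) excludes. So $(\tau_0+\tau_1)/\sqrt2\le e^{-7\eps}$ for some $\eps>0$ that depends only on $E$.

Take $c$ from Proposition \ref{stability}, and let $n>1/c$ and $d\ge(\delta_2-c)n$. By part (ii) of that proposition and the minimax theorem, there is a complex measure $\varpi$ on $E$, of total variation at most $e^{\eps n}$, such that on $\FF_1$,
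\[
2^{-n/2}W_{(1,1)}\le e^{-cn}O+\Lambda,\qquad\text{where}\quad\Lambda:=\re\int_EW_{Z(it)}\,d\varpi(t).
\]
By part (i) and the estimate above, $|\Lambda|\le e^{2\eps n}O$ on $\FF_1$ and $|\Lambda\otimes\Lambda|\le e^{-3\eps n}O\otimes O$ on $\FF_2$. Apply \eqref{tensor} first to the displayed inequality. Then expand $(e^{-cn}O+\Lambda)^{\otimes\ell}$ and apply \eqref{tensor} to each term, grouping the factors $\Lambda$ in pairs. For $f\in\FF_\ell$ with $f(0)=1$ this gives
\[
2^{-\ell n/2}\sum f\le\sum_{j=0}^\ell\binom\ell j\exp\big(-n\big(c(\ell-j)+3\eps\lfloor j/2\rfloor-2\eps\big)\big).
\]
If $\ell\ge1+3\eps/c$, the right-hand side is at most $2^\ell e^{-\eps n}$.
\end{proof}

\section{Appendix: The function $\omega$}\label{app}

We define $\omega=\lambda-\eta$ for each $q$ and verify \eqref{eta}. Evenness, holomorphy for $|\re s|<2$, and the values $\omega(0)=\delta_q$ and $\omega(1)=0$ can be read off from the formulas.

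\medskip\noindent
{\bf The case $q=2$.} Here $k(s)=2/\cos(\pi s/2)$. Put
\[
\eta(s):=\frac{s}{2\sin(\pi s/2)}.
\]
Then $\eta k=2s/\sin\pi s$, and both sides of (a) equal $2/\sin\pi s$. Properties (b) and (c) are immediate. For (d), note that $\eta(it)=O(te^{-\pi t/2})$, while the integral has order $e^{-\pi t/2}$.

\medskip\noindent
{\bf The case $q=3$.} With $\phi:=\pi s/3$ we have $k(s)=3/(2\cos\phi-1)$. Put
\[
\eta(s):=\frac{2+\sqrt3\,s/\sin\phi}{3(1+2\cos\phi)}.
\]
Then $\eta k=(2\sin\phi+\sqrt3\,s)/\sin\pi s$. With $\chi:=\cos(\phi-\pi/6)$, both sides of (a) equal $1/(\chi(2\chi-\sqrt3))$. Properties (b) and (c) are immediate. For (d), both $\eta(it)$ and the integral have order $e^{-\pi t/3}$.

\medskip\noindent
{\bf The case $q=4$.} Here $k(s)=4/(1-s^2)$. Put
\[
\omega(s):=(1-s^2)J(s),\qquad J(s):=\int_0^\infty\frac{\cosh sv}{e^v+e^{2v}}\,dv.
\]
Then $\eta k=3/(1-s^2)-4J$, and
\[
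J(s)+J(1-s)=\int_0^\infty e^{-3v/2}\cosh\big((s-\tfrac12)v\big)\,dv=\frac{3}{2(1+s)(2-s)}.
\]
So both sides of (a) equal $3/(s(2-s)(1-s^2))$. Integration by parts gives
\[
\eta(s)=\int_0^\infty\frac{1+3e^v}{(1+e^v)^3}\cosh sv\,dv=\frac3{8s}\int_0^\infty\frac{\sinh sv}{\cosh^4(v/2)}\,dv.
\]
The sine transform of a positive, strictly decreasing, integrable function is positive at positive arguments, which gives (b). Moreover, $\eta(s)=O(1/|s|)$ for $|\re s|\le\frac32$. This gives (c), and also (d), since the integral in (d) has order $1/t$.

\section*{References}
{\small
\begin{itemize}
\item[{[1]}] O. Alrabiah, V. Guruswami, Binary code rate bounds via classical--quantum channels, 2026, arXiv:2608.09347.
\item[{[2]}] R.J. Baxter, {\em Exactly Solved Models in Statistical Mechanics}, Academic Press, London, 1982.
\item[{[3]}] Y. Ben-Haim, S. Litsyn, A new upper bound on the rate of non-binary codes, {\em Advances in Mathematics of Communications} 1 (2007) 83--92.
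\item[{[4]}] L.N. Coregliano, F.G. Jeronimo, C. Jones, A complete linear programming hierarchy for linear codes, 2021, arXiv:2112.09221.
\item[{[5]}] L.N. Coregliano, F.G. Jeronimo, C. Jones, N. Linial, E. Loyfer, Higher-order Delsarte dual LPs: lifting, constructions and completeness, 2025, arXiv:2501.04854.
\item[{[6]}] P. Delsarte, {\em An Algebraic Approach to the Association Schemes of Coding Theory}, Philips Research Reports Supplements 10, 1973.
\item[{[7]}] W. Gay, F.G. Jeronimo, L. Liu, The honeycomb framework for code bounds, 2026, arXiv:2608.20287.
\item[{[8]}] D.C. Gijswijt, H.D. Mittelmann, A. Schrijver, Semidefinite code bounds based on quadruple distances, {\em IEEE Transactions on Information Theory} 58 (2012) 2697--2705.
\item[{[9]}] D. Gijswijt, A. Schrijver, H. Tanaka, New upper bounds for nonbinary codes based on the Terwilliger algebra and semidefinite programming, {\em Journal of Combinatorial Theory, Series A} 113 (2006) 1719--1731.
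\item[{[10]}] M. Laurent, Strengthened semidefinite programming bounds for codes, {\em Mathematical Programming, Series B} 109 (2007) 239--261.
\item[{[11]}] B. Litjens, S. Polak, A. Schrijver, Semidefinite bounds for nonbinary codes based on quadruples, {\em Designs, Codes and Cryptography} 84 (2017) 87--100.
\item[{[12]}] E. Loyfer, N. Linial, New LP-based upper bounds in the rate-vs.-distance problem for linear codes, 2022, arXiv:2206.09211.
\item[{[13]}] R.J. McEliece, E.R. Rodemich, H. Rumsey, L.R. Welch, New upper bounds on the rate of a code via the Delsarte--MacWilliams inequalities, {\em IEEE Transactions on Information Theory} 23 (1977) 157--166.
\item[{[14]}] OpenAI, {\em Ten Advances in Mathematics and Theoretical Computer Science}, Chapters 1 and 2, 2026.
\item[{[15]}] E.M. Rains, New asymptotic bounds for self-dual codes and lattices, {\em IEEE Transactions on Information Theory} 49 (2003) 1261--1274.
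\item[{[16]}] A. Salmon, The half-rate linear programming bound for binary codes is $\frac12-\frac1\pi$, 2026, arXiv:2609.03736.
\item[{[17]}] A. Salmon, The rate of the Delsarte bound for binary codes and spheres, 2026, arXiv:2610.21263.
\item[{[18]}] A. Schrijver, New code upper bounds from the Terwilliger algebra and semidefinite programming, {\em IEEE Transactions on Information Theory} 51 (2005) 2859--2866.
\end{itemize}
}

\end{document}
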